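\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\TV}{TV}
\def\pa{\partial}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\mx{{\bf x}}
\def\mz{{\bf z}}
\def\mv{{\bf v}}
\def\ma{{\bf a}}
\def\mff{{\mathfrak f}}
\def\cU{{\mathcal U}}
\def\one{{\bf 1}}

\begin{document}
\title{Asymptotic profiles for multidimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time behaviour in $L^1$ of integrable entropy solutions to scalar conservation laws in any space dimension, for every smooth flux which is not affine to infinite order at the origin. For a generic flux, and for the multidimensional Burgers equation, the profile is an $N$-wave whose mass is itself an $N$-wave, in a second direction and in the time $\log t$. The proof joins an anisotropic blow-up at $t=\infty$ with a reduction of the space dimension and a compactness argument for the reduced equation.
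\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for the scalar conservation law
\begin{equation}\label{cl}
\pa_t u+\Div_\mx \mff(u)=0\,,\qquad u(0,\cdot)=u_0\in L^1(\R^d)\cap L^\infty(\R^d)\,,
\end{equation}
where $d\ge2$, $\mff=(f_1,\dots,f_d)\in C^\infty(\R;\R^d)$ and $\mff(0)=0$. The standard example is the multidimensional Burgers equation, for which $f_j(\la)=\la^{j+1}/(j+1)$. A localised disturbance governed by \eqref{cl} is subject to
\begin{itemize}
\item spreading, since different states $\la$ travel with different velocities $\mff'(\la)$;
\item dissipation in shocks, which erases most of the information about $u_0$.
\end{itemize}
The problem has been known to be well posed since the work of Kruzhkov \cite{Kru}. The shape which these two effects eventually give to the solution has, to the best of our knowledge, been identified only for essentially one-dimensional fluxes. Here we identify it in general. We begin with the notion of solution and our only assumption on the flux.

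\begin{definition}
A bounded function $u\in C([0,\infty);L^1_{loc}(\R^d))$ with $u(0)=u_0$ is an entropy solution to \eqref{cl} if
$$
\pa_t|u-\la|+\Div_\mx\Bigl({\rm sgn}(u-\la)\bigl(\mff(u)-\mff(\la)\bigr)\Bigr)\le0
$$
in the sense of distributions for every $\la\in\R$.
\end{definition}

We assume that some derivative of $\mff$ of order at least two does not vanish at the origin, as is the case for every analytic flux which is not affine. Then, for an integer $k\ge1$,
$$
\mff'(\la)=\mv_0+\la^k\mv_1+\la^{k+1}\mv_2+O(\la^{k+2})\,,\qquad \mv_1\ne0\,.
$$
Put $\kappa=1$ if $\mv_1,\mv_2$ are linearly independent and $\kappa=0$ otherwise. We pass to the frame moving with velocity $\mv_0$, and to a basis which starts with $\mv_1$ (with $\mv_1,\mv_2$ if $\kappa=1$). Thus, without loss of generality,
\begin{equation}\label{nf}
\begin{gathered}
f_1'(\la)=\la^k+O(\la^{k+1})\,,\qquad f_2'(\la)=\kappa\la^{k+1}+O(\la^{k+2})\,,\\
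f_j'(\la)=O(\la^{k+2})\,,\quad j\ge3\,.
\end{gathered}
\end{equation}
A generic flux has $k=\kappa=1$, and so does the Burgers flux. We write $\mx=(x,y,\mz)\in\R\times\R\times\R^{d-2}$.

In one dimension, the convergence to $N$-waves is a classical theorem of Lax \cite{Lax}; see also \cite{Daf}. Liu and Pierre \cite{LP} derived it for power-like fluxes from a study of solutions issuing from a Dirac mass. For $f_1'(\la)=\la^k$ the non-negative wave of mass $m$ is
\begin{equation}\label{N}
N_m(t,x)=\Bigl(\frac xt\Bigr)^{1/k}\quad\text{for}\quad 0<x<\Bigl(\frac{k+1}{k}\,m\Bigr)^{\frac k{k+1}}t^{\frac1{k+1}}\,,
\end{equation}
and $N_m=0$ elsewhere. For viscous equations with convection in one fixed direction, profiles are also known in several dimensions \cite{EVZ}.

For \eqref{cl} with $d\ge2$ the available results concern decay; see \cite{Con,Pan20}, and \cite{CF} for periodic data. Silvestre \cite{Sil} obtained algebraic decay in $L^\infty$ for integrable data and genuinely nonlinear fluxes. Serre and Silvestre \cite{SS} proved the scale invariant estimate for the Burgers equation, which in the plane reads $\|u(t)\|_\infty\le C\|u_0\|_1^{1/4}t^{-1/2}$. The description of the asymptotic behaviour of integrable solutions is the stated motivation of Serre's subsequent work \cite{Ser21} on the planar Burgers equation with measure data.

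The obstacle is already visible for that equation. The scaling which preserves both the equation and the mass is $u\mapsto\nu u(\nu^2t,\nu x,y)$, and it leaves $y$ unchanged. On the other hand, it predicts a velocity of order $1/t$ in the direction $y$, which is not integrable in time. Hence $y$ can neither be rescaled by a power of $t$ nor be treated as a parameter. We shall see that the mass per unit length in $y$ asymptotically obeys a new conservation law,
\begin{equation}\label{burg}
\pa_s m+\gamma\,\pa_y\frac{m^2}{2}=0\,,\qquad s=\log t\,,\qquad\gamma=\frac{k+1}{k(k+2)}\,.
\end{equation}
It is the Burgers equation whatever the value of $k$, and its $N$-wave of mass $M$ is
$$
B_M(s,y)=\frac{y}{\gamma s}\,\one_{\{0<y<\sqrt{2\gamma Ms}\}}\,.
$$
Accordingly, for $t>1$ and $0\le P\in L^1(\R^{d-1-\kappa})$ we define
\begin{equation}\label{prof}
\cU_P(t,\mx)=N_m(t,x)\,,\quad\text{where}\quad
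m=\begin{cases}B_{P(\mz)}(\log t,y)\,,&\kappa=1\,,\\ P(y,\mz)\,,&\kappa=0\,.\end{cases}
\end{equation}
If $d=2$ and $\kappa=1$, then $P$ is just a number. Let $u^\pm=\max\{\pm u,0\}$ and $\iota(x,y,\mz)=((-1)^kx,(-1)^{k+1}y,\mz)$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $\mff$ satisfy \eqref{nf} and let $u$ be the entropy solution to \eqref{cl}. Then there exist unique non-negative $P,Q\in L^1(\R^{d-1-\kappa})$ such that
$$
\lim_{t\to\infty}\Bigl(\|u^+(t)-\cU_P(t)\|_{L^1(\R^d)}+\|u^-(t)-\cU_Q(t)\circ\iota\|_{L^1(\R^d)}\Bigr)=0\,.
$$
Moreover, $\int P-\int Q=\int u_0$, and $Q=0$ if $u_0\ge0$.
\end{theorem}

No genuine nonlinearity is required: the flux may be degenerate in any direction away from $\la=0$, and $f_3,\dots,f_d$ may vanish identically. We also obtain the exact rate of decay, which is
$$
R(t)=\bigl(t^2(\log t)^\kappa\bigr)^{-\frac1{2k+2}}\,.
$$

\begin{theorem}\label{decay}
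Assume in addition that $u_0$ has compact support. Then $\|u(t)\|_\infty/R(t)$ remains bounded as $t\to\infty$. It also remains bounded away from zero, unless $P=Q=0$. If $d=2$ and $\kappa=1$, then
$$
\lim_{t\to\infty}\frac{\|u(t)\|_\infty}{R(t)}=\Bigl(\frac{2(k+1)(k+2)}{k}\max\{P,Q\}\Bigr)^{\frac1{2k+2}}\,.
$$
\end{theorem}

For the equation considered in \cite{Ser21} the two theorems take an explicit form.

\begin{corollary}
Let $u\ge0$ be a bounded entropy solution of mass $M<\infty$ to $u_t+uu_x+u^2u_y=0$. Then $u(t)-\frac xt\one_{D(t)}\to0$ in $L^1(\R^2)$, where
$$
D(t)=\Bigl\{(x,y):\ x>0\,,\ \ \frac{x^2\log t}{3t}<y<\sqrt{\tfrac43M\log t}\,\Bigr\}\,.
$$
If $u_0$ has compact support, then $t^{1/2}(\log t)^{1/4}\|u(t)\|_\infty\to(12M)^{1/4}$.
\end{corollary}

The strategy is borrowed from the work of Erceg and Mitrovi\'c \cite{EM} on strong traces at $t=0$, which builds on ideas of Vasseur \cite{Vas} and Panov \cite{Pan05}. They truncate the solution to an interval of states, adapt the coordinates and an anisotropic blow-up to that interval, and turn the degenerate directions into parameters. Compactness is then needed only for the reduced equation. We carry out this programme at $t=\infty$, where the interval of states shrinks to zero, in the following steps.
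\begin{enumerate}[label=(\alph*)]
\item We place a non-negative solution under a planar $N$-wave (Lemma \ref{barrier}). The variables $\mz$ then become parameters, up to an error integrable in time (Lemma \ref{reduce}).
\item In the plane we replace $x$ by the mass of the rarefaction fan to the left of $x$. The equation becomes an approximate kinetic formulation of \eqref{burg}.
\item A De Giorgi iteration for this equation yields the logarithmic gain in the decay (Theorem \ref{logdecay}).
\item A second reduction of the dimension shows that the solution is close to an $N$-wave on most lines $y={\rm const}$. A blow-up in $(s,y)$ and compensated compactness identify the mass of this wave (Theorem \ref{plane}).
\item Solutions of variable sign are handled by truncation at $\la=0$.
\end{enumerate}

Section 2 contains step (a). Sections 3 and 4 treat non-negative solutions in the plane. Theorems \ref{main} and \ref{decay} are proved in Section 5, and the last section lists some consequences and limitations.

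\section{Planar waves}

We use freely the basic properties of entropy solutions \cite{Kru,Daf}: the comparison principle, $L^1$-contraction, conservation of mass, finite speed of propagation, and the fact that the total variation does not increase. Solutions may start at any initial time. We also need the dependence on the flux \cite{BP,HR}. If $u,w$ are entropy solutions with fluxes $\mff,\tilde\mff$ and the same datum $u_0\in L^1\cap L^\infty\cap BV$, then
\begin{equation}\label{cd}
\|u(t)-w(t)\|_1\le C_d\,t\,\TV(u_0)\max_{|\la|\le\|u_0\|_\infty}|\mff'(\la)-\tilde\mff'(\la)|\,.
\end{equation}
This gives the following way of lowering the dimension.

\begin{lemma}\label{reduce}
Let $u$ be an entropy solution with $u(T)\in L^1\cap L^\infty\cap BV$, and let $1\le l<d$. Let $w$ be the entropy solution with the flux $(f_1,\dots,f_l,0,\dots,0)$ and $w(T)=u(T)$. Then, for $t\ge T$,
$$
\|u(t)-w(t)\|_1\le C_d\TV(u(T))\int_T^t\max_{j>l}\ \max_{|\la|\le\|u(t')\|_\infty}|f_j'(\la)|\,dt'\,.
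$$
For almost every value of the last $d-l$ variables, $w$ is the entropy solution of the corresponding $l$-dimensional problem.
\end{lemma}

\begin{proof}
Let $\tilde S$ be the semigroup of the reduced flux and let $T=t_0<\dots<t_n=t$. Since $\tilde S$ is contractive,
$$
\|u(t)-w(t)\|_1\le\sum_i\|u(t_{i+1})-\tilde S_{t_{i+1}-t_i}u(t_i)\|_1\,.
$$
We apply \eqref{cd} to each term and refine the partition. The Riemann sums converge because the integrand is monotone. The function obtained by solving the $l$-dimensional problem on each slice is an entropy solution on $\R^d$, so it equals $w$ by uniqueness.
\end{proof}

Let $h\in C^2([0,\infty))$ be such that $h(0)=0$ and $h'$ is an increasing bijection of $[0,\infty)$, with inverse $r$. Put
$$
N^h_m(t,x)=r(x/t)\,\one_{\{0<x<\ell_m(t)\}}\,,\qquad\text{where}\quad\int_0^{\ell_m(t)}r(x/t)\,dx=m\,.
$$
For $t>0$ this is an entropy solution to $w_t+h(w)_x=0$. The next estimate is classical in substance, and we include its short proof.

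\begin{lemma}\label{oned}
Let $w$ be the entropy solution to $w_t+h(w)_x=0$ with a bounded datum $w_0\ge0$ of mass $m$, supported in $[0,X]$. Then
$$
\|w(t)-N^h_m(t)\|_1\le2X\,\|N^h_m(t)\|_\infty\,.
$$
\end{lemma}

\begin{proof}
By the Lax--Oleinik formula \cite{Lax,Daf},
$$
\int_x^\infty w(t)=\max_{x'\le x}\Bigl\{\int_{x'}^\infty w_0-\int_0^{x-x'}r(\xi/t)\,d\xi\Bigr\}\,,
$$
and $w(t,x)=r((x-x')/t)$ for a.e.~$x$, where $x'$ is the maximiser. We have $x'=x$ for $x<0$ and $x'\ge0$ for $x>0$, so $w\le r(x^+/t)$. The two masses being equal, it follows that $\|w(t)-N^h_m(t)\|_1=2\int_\ell^\infty w(t)$, where $\ell=\ell_m(t)$. For $x=\ell$ the expression in braces is non-positive if $x'\ge X$. Otherwise it is at most $m-\int_0^{(\ell-X)^+}r(\xi/t)\,d\xi\le X\,r(\ell/t)$.
\end{proof}

By \eqref{nf} there is $\la_0>0$ such that $f_1''>0$ on $(0,\la_0]$. Unless stated otherwise, $h$ is from now on a fixed function as above with $h=f_1$ on $[0,\la_0]$. Then $r(v)\sim v^{1/k}$ as $v\to0$. Consequently, as $m/t\to0$,
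\begin{equation}\label{NhN}
\begin{gathered}
\|N^h_m(t)\|_\infty^{k+1}\sim\frac{k+1}{k}\,\frac mt\,,\qquad \ell_m(t)\sim\Bigl(\frac{k+1}k\,m\Bigr)^{\frac k{k+1}}t^{\frac1{k+1}}\,,\\
\|N^h_m(t)-N_m(t)\|_1=o(1)\,m\,.
\end{gathered}
\end{equation}
For the last relation, note that the two waves have the same mass and that their ratio tends to one uniformly on the shorter of the two supports.

\begin{lemma}\label{barrier}
Let $u\ge0$ be an entropy solution with a bounded, compactly supported datum. There exist $T\ge e$, $a_0>0$ and $x_0\in\R$, with $a_0/T$ as small as we wish, such that
$$
u(t,\mx)\le N^h_{a_0}(t,x+x_0)\le\la_0\,,\qquad t\ge T\,.
$$
In particular, $\|u(t)\|_\infty\le Ct^{-1/(k+1)}$ for $t\ge T$.
\end{lemma}

\begin{proof}
We first show that $K_*=\lim_{t\to\infty}\|u(t)\|_\infty$ vanishes. Suppose that $K_*>0$. Let $\check f_K$ and $\hat f_K$ be the convex and the concave envelope of $f_1$ on $[0,K]$. Their difference $D_K=\hat f_K-\check f_K$ is concave, of class $C^1$, and vanishes at $K$. For $K\le K_*+1$ it has a Lipschitz constant $\Lambda$ independent of $K$.

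Since $f_1$ is not affine on $[0,K_*]$, we have $D:=D_{K_*}(\beta_0)>0$ for some $\beta_0\in(0,K_*)$, and then $D_K(\beta_0)\ge D$ for all $K\ge K_*$. Choose $\beta_0<\beta<K_*<K<K_*+1$ with $\Lambda(K-\beta)<D$. Then $D_K(\beta)<D_K(\beta_0)$, and concavity gives $\hat f_K'(\beta)<\check f_K'(\beta)$.

For suitable $t_0$ and $X$ we have $u(t_0)\le K\one_{\{|x|\le X\}}$. Compare $u$ with the planar Riemann solutions issuing from $K\one_{\{x\ge-X\}}$ and $K\one_{\{x\le X\}}$. This shows that $u(t_0+t)$ can exceed $\beta$ only where
$$
-X+t\check f_K'(\beta)\le x\le X+t\hat f_K'(\beta)\,.
$$
This set is empty for large $t$, contradicting $\beta<K_*$.

Hence $\|u(t)\|_\infty\to0$. Since $\mff'(0)=0$, the function $u(T)$ is supported in $\{|x|\le X_T\}$ with $X_T=o(T)$. Put $x_0=X_T+Th'(\|u(T)\|_\infty)$ and define $a_0$ by $\ell_{a_0}(T)=x_0+X_T$. Then $u(T)\le N^h_{a_0}(T,\cdot+x_0)$. As $\ell_{a_0}(T)=o(T)$, both $a_0/T$ and $\|N^h_{a_0}(T)\|_\infty$ tend to zero as $T\to\infty$. For large $T$ the wave $N^h_{a_0}$ is therefore an entropy solution with the flux $\mff$ on $\{t\ge T\}$, and the comparison principle applies.
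\end{proof}

We record two properties of the profiles. The waves $N_m$, $N^h_m$ and $B_m$ increase with their mass $m$, so two waves of the same family with masses $m,m'$ are at $L^1$-distance $|m-m'|$. Hence
\begin{equation}\label{iso}
\|\cU_P(t)-\cU_{P'}(t)\|_1=\|P-P'\|_1\,.
\end{equation}
Furthermore, with $R=R(t)$,
\begin{equation}\label{self}
\cU_P(t,\mx)=R\,\Theta_P\Bigl(\frac{x}{tR^k},\frac{y}{(\log t)^{\kappa/2}},\mz\Bigr)\,,\qquad tR^{k+1}(\log t)^{\kappa/2}=1\,,
\end{equation}
where $\Theta_P(\mx)=N_m(1,x)$, with $m=B_{P(\mz)}(1,y)$ if $\kappa=1$ and $m=P(y,\mz)$ if $\kappa=0$. Since $tR^k\to\infty$, a fixed translation in $x$ changes $\cU_P(t)$ by $o(1)$ in $L^1$.

\section{Decay of solutions to \eqref{cl} under conditions (A1)--(A2)}

In this section and the next one we assume:
\begin{itemize}
\item[(A1)] $d=2$, and \eqref{nf} holds with $\kappa=1$;
\item[(A2)] $u\ge0$ is an entropy solution of mass $M>0$, whose datum (given at some initial time) is bounded and compactly supported.
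\end{itemize}
By Lemma \ref{barrier}, after a translation in $x$, we have $u\le N^h_{a_0}$ for $t\ge T$. The ratio $a_0/T$ is taken small, depending only on $\mff$. Constants denoted by $C$ may depend on $\mff$ and $u$, but on no other parameter.

For $x>0$ and $t\ge T$ we introduce new variables $s,c$ and a new unknown $g$ by
$$
\begin{gathered}
s=\log t\,,\qquad p=r(x/t)\,,\qquad c=\int_0^xr(\xi/t)\,d\xi=t\bigl(ph'(p)-h(p)\bigr)\,,\\
u(t,x,y)=p\,g(s,c,y)\,.
\end{gathered}
$$
Then $0\le g\le1$, $g=0$ for $c>a_0$, and $u\,dx=g\,dc$. The wave $N^h_m$ corresponds to $\one_{\{c<m\}}$. We have $\pa_xc=p$ and $\pa_tc=-h(p)$. Testing \eqref{cl} with $\varphi(s,c(t,x^+),y)$, we obtain
\begin{equation}\label{kin}
\pa_sg+\pa_yJ=\pa_c\mu\,,\qquad J=\frac{t f_2(gp)}{p}\,,\quad\mu=t\bigl(gf_1(p)-f_1(gp)\bigr)\,.
\end{equation}
As $u=0$ for $x<0$, test functions in \eqref{kin} need not vanish at $c=0$. They may be taken locally Lipschitz, since $g$ is continuous in $s$ with values in $L^1$ and has bounded support on bounded time intervals.

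Put $V(s,c)=tf_2(p)/p$. For $c\le5a_0$ the quantity $p$ is small, and \eqref{nf} gives $c=\frac k{k+1}tp^{k+1}(1+O(p))$, as well as
\begin{align*}
\mu&=t\,gp\int_{gp}^p\Bigl(\frac{f_1(\la)}\la\Bigr)'d\la=\frac ck\,g(1-g^k)\,(1+O(p))\,,\\
Vg-J&=t\,g\int_{gp}^p\Bigl(\frac{f_2(\la)}\la\Bigr)'d\la=\gamma c\,g(1-g^{k+1})\,(1+O(p))\,,\\
\pa_cV&=\frac{(f_2(p)/p)'}{pf_1''(p)}=\gamma\,(1+O(p))\,.
\end{align*}
Since $\gamma\le2/3$, in this range we have
\begin{equation}\label{struct}
\begin{gathered}
\frac c{2k}\,g(1-g)\le\mu\le2c\,g(1-g)\,,\qquad0\le J\le Vg\le J+C\mu\,,\\
V(s,0)=0\,,\qquad\gamma/2\le\pa_cV\le1\,.
\end{gathered}
\end{equation}
Moreover, $\pa_cV\to\gamma$ uniformly as $s\to\infty$. Thus \eqref{kin} resembles the kinetic formulation \cite{LPT} of \eqref{burg}, with $c$ as the kinetic variable. Let
$$
E(s,a)=\int_\R\int_a^\infty g(s,c,y)\,dc\,dy\,,\qquad b(s)=\inf\{a>0:E(s,a)=0\}\le a_0\,.
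$$
Both are non-increasing in $s$, because $\mu\ge0$. The aim of the section is the following estimate.

\begin{theorem}\label{logdecay}
Under (A1)--(A2), for $s\ge\log T$ we have $b(s)\le Cs^{-1/2}$, and $g(s,c,y)=0$ for $|y|>C\sqrt s$. In particular, $\|u(t)\|_\infty\le CR(t)$.
\end{theorem}

We start with a local bound. Estimates of this kind are due to Silvestre \cite{Sil}. We need uniformity with respect to a family of rescaled fluxes, so we give a proof, following the method of \cite{SS}. It rests on Serre's inequality \cite{Ser18}: if $\mathsf T$ is a bounded, compactly supported field of positive semi-definite symmetric $3\times3$ matrices on $\R^3$, whose row-wise divergence is a finite measure, then
\begin{equation}\label{serre}
\int_{\R^3}(\det\mathsf T)^{1/2}\le C\,\|\Div\mathsf T\|_{\mathcal M}^{3/2}\,.
\end{equation}

\begin{lemma}\label{local}
There is $\eps_0>0$ with the following property. Let $0<A\le a_0$, $0<\delta\le1$, $s_1\ge\log T+1$, $c_1\in[A,4A]$ and $y_1\in\R$. If the mean value of $g$ over the box with centre $(s_1,c_1,y_1)$ and sides $\delta,\delta A,\delta A$ is at most $\eps_0$, then $g\le1/2$ a.e.~near the centre.
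\end{lemma}

\begin{proof}
Put $t_1=e^{s_1}$ and $\alpha=(A/t_1)^{1/(k+1)}\le(a_0/T)^{1/(k+1)}$. The rescaled function
$$
v(t,x,y)=\alpha^{-1}u(t_1t,\,t_1\alpha^kx,\,Ay)
$$
is an entropy solution with the flux $\mff^\alpha(\la)=(\alpha^{-k-1}f_1(\alpha\la),\alpha^{-k-2}f_2(\alpha\la))$. As $\alpha\to0$, we have $(\mff^\alpha)'\to(\la^k,\la^{k+1})$ in $C^2$ on bounded intervals.

On the box, $v=(p/\alpha)g$ and $2\theta\le p/\alpha\le K$, where $\theta,K>0$ depend only on $k$. The derivatives of $c/A$ with respect to the rescaled $x$ and $t$ are $p/\alpha$ and $-f_1^\alpha(p/\alpha)$. Hence, in the rescaled variables, the box contains a ball of radius $\delta/C$ around its centre, on which $0\le v\le K$ and the mean of $v$ is at most $C\eps_0$. It suffices to show that $v\le\theta$ near the centre. The equation is invariant under translations and dilations of $(t,x,y)$, so we may assume that the ball is the unit ball centred at the origin.

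Let $\tau=(8+8\max_{[0,K]}|(\mff^\alpha)'|)^{-1}$. At some time in $(-2\tau,-\tau)$ the integral of $v$ over the disc of radius $1/2$ is at most $C\eps_0$. We restart the solution at this time, setting it equal to zero outside the disc. By the finite speed of propagation, this does not change $v$ near the origin. Now $F(t,a)=\|(v(t)-a)^+\|_1$ is non-increasing in $t$, and $F(-\tau,0)\le C\eps_0$.

For $\theta/2\le a<a+\beta\le\theta$ and $-\tau\le t'<t''\le0$ consider
$$
\mathsf T=\one_{\{t'<t<t''\}}\int_a^{\max\{v,a\}}\ma(\la)\otimes\ma(\la)\,d\la\,,\qquad\ma=\bigl(1,(\mff^\alpha)'\bigr)\,.
$$
For $t'<t<t''$ its $i$-th row is the entropy--entropy flux pair of the entropy
$$
\ma_i(a)(v-a)^++\int_a^K\ma_i'(\la)(v-\la)^+\,d\la\,.
$$
The entropy production of $(v-\la)^+$ after time $t'$ is a non-positive measure of total variation at most $F(t',\la)$. Therefore $\|\Div\mathsf T\|_{\mathcal M}\le CF(t',a)$.

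For small $\alpha$ the restriction of $(\mff^\alpha)'$ to $[\theta/2,K]$ parametrises the graph of a uniformly convex function, and $(f_1^\alpha)''\ge1/C$ there. Hence on this interval
$$
\bigl|\det\bigl(\ma(\la_1),\ma(\la_2),\ma(\la_3)\bigr)\bigr|\ge C^{-1}\prod_{i<j}|\la_i-\la_j|\,.
$$
By the Gram identity, $\det\mathsf T$ is one sixth of the integral of the square of this determinant over $[a,v]^3$. So $\det\mathsf T\ge\beta^9/C$ where $v>a+\beta$ and $t'<t<t''$. Now \eqref{serre} yields
$$
(t''-t')F(t'',a+\beta)\le K\,\bigl|\{t'<t<t'',\ v>a+\beta\}\bigr|\le C\beta^{-9/2}F(t',a)^{3/2}\,.
$$
Thus the numbers $F_n=F\bigl(-\frac\tau2(1+2^{-n}),\,\theta(1-2^{-n-1})\bigr)$ satisfy $F_{n+1}\le C^{n+1}F_n^{3/2}$ and $F_0\le C\eps_0$. If $\eps_0$ is small, then $F_n\to0$, i.e.~$v\le\theta$ for $t\ge-\tau/2$.
\end{proof}

The next lemma is the central estimate. It says that a small mass above a given level of $c$ is removed completely from a slightly higher level, with a threshold proportional to the time allowed.

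\begin{lemma}\label{dg}
Let $L=48k+9$. There is $\eps_1>0$ such that, for all $s_0\ge\log T$, $A>0$, $0<\delta\le1$ and $\tau\ge1$, the conditions
$$
b(s_0)\le4A\qquad\text{and}\qquad E(s_0,A)\le\eps_1\delta^{15}A^2\tau
$$
imply $b(s_0+4L\tau)\le(1+\delta)A$.
\end{lemma}

\begin{proof}
We may assume $A\le a_0$. Replacing $g$ by $g(s,Ac,Ay)$, and dividing $J,\mu,V$ by $A$, preserves \eqref{kin} and \eqref{struct}, and divides masses by $A^2$. Lemma \ref{local} is formulated invariantly under this change. So let $A=1$; then $g=0$ for $c>4$ and $s\ge s_0$. For $a\ge1$ put $\rho_a(s,y)=\int_a^\infty g\,dc\le3$. In steps I and II we take $a\in[1,2]$ and use only the condition $b(s_0)\le4$.

\smallskip
\noindent\textbf{I.} We claim that
\begin{equation}\label{inter}
\int_{s_0}^\infty\!\!\int_\R\rho_a^4\,dy\,ds\le C\bigl(E(s_0,a)^2+E(s_0,a)\bigr)\,.
\end{equation}
We use an interaction functional of Bony--Varadhan type (cf.~\cite{GP}). With all integrals in $c$ taken over $(a,4)$, let
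$$
\rho=\rho_a\,,\quad j=\int J\,dc\,,\quad\tilde\rho=\int(c-a)g\,dc\,,\quad\tilde\jmath=\int(c-a)J\,dc\,.
$$
By \eqref{kin},
$$
\pa_s\rho+\pa_yj\le0\,,\qquad\pa_s\tilde\rho+\pa_y\tilde\jmath=-\int\mu\,dc\,.
$$
The second relation shows that the integral of $\mu$ over $\{s>s_0,\ c>a\}$ is at most $3E(s_0,a)$. It also shows that $Z=\int_{-\infty}^y\tilde\rho$ is locally Lipschitz, with $\pa_sZ\le-\tilde\jmath$. Using $Z\ge0$ as a test function in the first relation, we get for every $s_1>s_0$
$$
\int_{s_0}^{s_1}\!\!\int_\R(\rho\tilde\jmath-\tilde\rho j)\,dy\,ds\le\int_\R(\rho Z)(s_0,y)\,dy\le3E(s_0,a)^2\,.
$$
On the other hand, by \eqref{struct},
\begin{align*}
\rho\tilde\jmath-\tilde\rho j+C\int\mu\,dc&\ge\frac12\iint(c-c')\bigl(V(c)-V(c')\bigr)g(c)g(c')\,dc\,dc'\\
&\ge\frac\gamma2\,\rho\int(c-\bar c)^2g\,dc\ \ge\ \frac\gamma{24}\,\rho^4\,.
\end{align*}
Here $\bar c$ is the barycentre of $g\,dc$, and the last step uses $0\le g\le1$. This proves \eqref{inter}.

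\smallskip
\noindent\textbf{II.} Let $s_1\ge s_0$ and $y_1\in\R$. We show that
\begin{equation}\label{cell}
\int_{s_1}^{s_1+L}\!\!\int_{|y-y_1|<L}\rho_a\,dy\,ds\le\eps_0\delta^3
\end{equation}
implies that $\rho_{a+\delta}=0$ a.e.~on the cell $\{12k+1<s-s_1<12k+2,\ |y-y_1|<1\}$.

To shorten the notation, let $s_1=y_1=0$. Take a non-decreasing Lipschitz function $\psi$ with $\psi=0$ for $c\le a+\delta/2$ and $\psi=1$ for $c\ge a+\delta$. For $s\ge1$ put
$$
\varphi=\psi(c)\,\Bigl(c-4+\frac{s-1}{4k}\Bigr)^{+}\,(L-4s-|y|)^+\,.
$$
By \eqref{cell} and Lemma \ref{local}, we have $g\le1/2$ a.e.~on $\{\varphi>0\}$. There \eqref{struct} gives $\mu\ge g/(4k)$ and $0\le J\le4g$, so that
$$
g\,\pa_s\varphi+J\,\pa_y\varphi-\mu\,\pa_c\varphi\le0\,.
$$
Hence $\iint g\varphi\,dc\,dy$ is non-increasing in $s$. It vanishes at $s=1$, so $g\varphi=0$. Since $\varphi>0$ on the cell when $c>a+\delta$, the implication follows.

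Its first consequence is that
\begin{equation}\label{small}
E(s_0,a)\le\eps_0\delta^3/L\quad\Longrightarrow\quad E(s_0+L,a+\delta)=0\,.
\end{equation}
Next, if \eqref{cell} fails, then by Jensen's inequality the integral of $\rho_a^4$ over the rectangle in \eqref{cell} is at least $\delta^{12}/C$, whereas the integral of $\rho_{a+\delta}$ over the cell is at most $6$. We sum over $s_1=s_0,s_0+1,\dots$ and $y_1\in\mathbb Z$. The rectangles have bounded overlap, so \eqref{inter} gives
$$
\int_{s_0+L}^\infty E(s,a+\delta)\,ds\le C\delta^{-12}\bigl(E(s_0,a)^2+E(s_0,a)\bigr)\,.
$$
By \eqref{small}, either the left hand side vanishes or $E(s_0,a)\le C\delta^{-3}E(s_0,a)^2$. In both cases the monotonicity of $E$ yields
\begin{equation}\label{step}
E(s_0+L+\tau',a+\delta)\le\frac{C_1}{\delta^{15}\tau'}\,E(s_0,a)^2\,,\qquad\tau'>0\,.
\end{equation}
Relations \eqref{small} and \eqref{step} hold for every $\delta\in(0,1]$, and with any later time in place of $s_0$.

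\smallskip
\noindent\textbf{III.} For $n\ge0$ let $\delta_n=2^{-n-1}\delta$, $s_{n+1}=s_n+L+2^{-n}\tau$ and
$$
E_n=E\bigl(s_n,\,1+(1-2^{-n})\delta\bigr)\,.
$$
By \eqref{step}, $E_{n+1}\le C_12^{16n+15}\delta^{-15}\tau^{-1}E_n^2$. Choose $\eps_1$ such that $2^{31}C_1\eps_1\le1$ and $8L\eps_1\le\eps_0$. By induction, $E_n\le\eps_1\delta^{15}\tau\,2^{-16n}$.

For $n=\lceil\tau\rceil$ we have $\tau\le2^n$, hence $E_n\le8\eps_1\delta_n^3\le\eps_0\delta_n^3/L$. By \eqref{small}, $E(s_n+L,1+\delta)=0$. Finally, $s_n+L\le s_0+(n+1)L+2\tau\le s_0+4L\tau$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{logdecay}:}
Suppose that $b(s_0)\le2^{-n}a_0$. We apply Lemma \ref{dg} with $A=2^{-n-2}a_0$, $\delta=1$ and $\tau=1+M/(\eps_1A^2)$, and obtain $b(s_0+C4^n)\le2^{-n-1}a_0$. Starting from $b(\log T)\le a_0$ and summing the waiting times, we get $b(s)\le Cs^{-1/2}$.

The function $m=\int_0^\infty g\,dc$ solves $\pa_sm+\pa_y\int J\,dc=0$, and $0\le\int J\,dc\le b(s)\,m$ by \eqref{struct}. So its support expands with speed at most $b(s)$, which gives the bound on $|y|$. The last assertion follows from $u(t)\le N^h_{b(s)}(t)$ and \eqref{NhN}.
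\qed

\section{Asymptotic profiles under conditions (A1)--(A2)}

We keep the notation of the previous section.

\begin{theorem}\label{plane}
Under (A1)--(A2) we have $\|u(t)-\cU_M(t)\|_1\to0$ as $t\to\infty$, and
$$
\limsup_{t\to\infty}\frac{\|u(t)\|_\infty}{R(t)}\le\|\Theta_M\|_\infty=\Bigl(\frac{2(k+1)(k+2)}k\,M\Bigr)^{\frac1{2k+2}}\,.
$$
\end{theorem}

\begin{proof}
By $L^1$-contraction and \eqref{iso}, it is enough to prove the first assertion for data of bounded variation. We assume this in steps I--III. Let
$$
m(s,y)=\int_\R u(e^s,x,y)\,dx=\int_0^\infty g\,dc\le b(s)\,,\qquad\chi=\one_{\{0<c<m(s,y)\}}\,.
$$

\noindent\textbf{I.} We first prove that
\begin{equation}\label{equil}
\|g(s)-\chi(s)\|_1=\|u(t)-N^h_{m(s,\cdot)}(t)\|_1\longrightarrow0\,,\qquad s=\log t\to\infty\,.
\end{equation}
Fix $\tau\ge1$ and put $t_0=e^{-\tau}t$. Let $w$ be the solution with the flux $(f_1,0)$ and $w(t_0)=u(t_0)$. By Lemma \ref{reduce} and Theorem \ref{logdecay},
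$$
\|u(t)-w(t)\|_1\le C\int_{t_0}^t\frac{dt'}{t'\sqrt{\log t'}}\le\frac{C\tau}{\sqrt{s-\tau}}\longrightarrow0\,.
$$

For $w$ the variable $y$ is a parameter. For a.e.~$y$ the datum $w(t_0,\cdot,y)$ has mass $m_0=m(s-\tau,y)\le b_0:=b(s-\tau)$, and it is supported in $[0,\ell_{b_0}(t_0)]$. Also, $w\le N^h_{a_0}$ by comparison. Using $\ell_{m_0}(t)\ge\ell_{m_0}(t-t_0)$, Lemma \ref{oned} and \eqref{NhN}, we obtain, with norms taken in $x$,
\begin{align*}
\|w(t)-N^h_{m_0}(t)\|_1&=2\int_{\ell_{m_0}(t)}^\infty w(t)\,dx\le2\,\|w(t)-N^h_{m_0}(t-t_0)\|_1\\
&\le4\,\ell_{b_0}(t_0)\,\|N^h_{b_0}(t-t_0)\|_\infty\le Cb_0\,e^{-\tau/(k+1)}\,.
\end{align*}
The left hand side vanishes for $|y|>C\sqrt{s-\tau}$, and $b_0\le C/\sqrt{s-\tau}$. Integrating in $y$, we get
$$
\limsup_{t\to\infty}\|u(t)-N^h_{m_0}(t)\|_{L^1(\R^2)}\le Ce^{-\tau/(k+1)}\,.
$$
Moreover, $\|N^h_{m(s,\cdot)}(t)-N^h_{m_0}(t)\|_1=\|m(s)-m_0\|_1\le\|u(t)-N^h_{m_0}(t)\|_1$. Since $\tau$ is arbitrary, \eqref{equil} follows.

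As $g(1-g)\le|g-\chi|$ and $\pa_cV\to\gamma$, we also have, by \eqref{struct},
\begin{equation}\label{Jeq}
|J-\gamma c\chi|\le Cc\,|g-\chi|+o(1)\,c\,g\,,\qquad s\to\infty\,.
\end{equation}

\noindent\textbf{II.} We now blow up at $s=\infty$. The limit is a hydrodynamic limit, in the spirit of \cite{PT}. For $\eps\to0$ let
$$
(g_\eps,\ \eps J_\eps)(\sigma,c,\eta)=(g,\ J)\Bigl(\frac\sigma{\eps^2},\,\eps c,\,\frac\eta\eps\Bigr)\,,\qquad m_\eps(\sigma,\eta)=\frac1\eps\,m\Bigl(\frac\sigma{\eps^2},\frac\eta\eps\Bigr)\,.
$$
Then $m_\eps=\int g_\eps\,dc$ and $\int m_\eps\,d\eta=M$. By Theorem \ref{logdecay}, $g_\eps$ and $J_\eps$ vanish unless $c\le C/\sqrt\sigma$ and $|\eta|\le C\sqrt\sigma$. In particular, $m_\eps\le C/\sqrt\sigma$.

Let $\Phi\in C^2$ be convex, $\Psi'(c)=\gamma c\,\Phi'(c)$ and $\Phi(0)=\Psi(0)=0$. Since $\mu\ge0$, equation \eqref{kin} gives
\begin{equation}\label{ent}
\pa_\sigma\int\Phi'(c)\,g_\eps\,dc+\pa_\eta\int\Phi'(c)\,J_\eps\,dc\le0\,,
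\end{equation}
with equality for linear $\Phi$. For $\sigma\ge\sigma_0>0$ the two integrals are uniformly bounded. By \eqref{equil} and \eqref{Jeq}, they differ from $\Phi(m_\eps)$ and $\Psi(m_\eps)$ by terms which tend to zero in $L^1(\R_\eta)$, uniformly in $\sigma\ge\sigma_0$.

By Murat's lemma \cite{Mur}, a family of non-positive distributions bounded in $W^{-1,\infty}_{loc}$ is precompact in $H^{-1}_{loc}$. Thus the div--curl lemma \cite{Tar} applies to the fields in \eqref{ent} with $\Phi(c)=c$ and $\Phi(c)=c^2/2$. If $\nu=\nu_{\sigma,\eta}$ is the Young measure of a subsequence of $(m_\eps)$, it gives
$$
\tfrac1{12}\langle\nu,c^4\rangle=\tfrac13\langle\nu,c\rangle\langle\nu,c^3\rangle-\tfrac14\langle\nu,c^2\rangle^2\quad\text{a.e.}
$$
This is equivalent to $\iint(c-c')^4\,d\nu(c)\,d\nu(c')=0$. Hence the subsequence converges in $L^1_{loc}((0,\infty)\times\R)$ to a function $\bar m\ge0$.

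By \eqref{ent}, $\bar m$ satisfies all entropy inequalities for \eqref{burg}. For a.e.~$\sigma$ it has mass $M$ and support in $\{|\eta|\le C\sqrt\sigma\}$. If $\sigma_0$ is a Lebesgue point of $\sigma\mapsto\bar m(\sigma)\in L^1(\R)$, then for $\sigma>\sigma_0$ the function $\bar m$ is the entropy solution with datum $\bar m(\sigma_0)$. Lemma \ref{oned}, applied with the flux $\gamma c^2/2$, yields
$$
\|\bar m(\sigma)-B_M(\sigma-\sigma_0,\cdot+C\sqrt{\sigma_0})\|_1\le4C\sqrt{\sigma_0}\,\|B_M(\sigma-\sigma_0)\|_\infty\,.
$$
Letting $\sigma_0\to0$, we find that $\bar m=B_M$. Therefore the whole family $(m_\eps)$ converges to $B_M$.

\smallskip
\noindent\textbf{III.} We upgrade this to convergence at the fixed time $\sigma=1$. By \eqref{ent} with linear $\Phi$, the functions $\sigma\mapsto\int m_\eps\phi\,d\eta$ are equi-Lipschitz near $\sigma=1$ for every $\phi\in C_c^1(\R)$. So $m_\eps(1)\rightharpoonup B_M(1)$ in $L^2(\R)$.

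By \eqref{ent} with $\Phi(c)=c^2/2$, the function $\sigma\mapsto\|m_\eps(\sigma)\|_2^2$ differs from a non-increasing one by $o(1)$, uniformly for $\sigma\ge1/2$. Hence, for $0<\beta<1/2$,
$$
\limsup_{\eps\to0}\|m_\eps(1)\|_2^2\le\frac1\beta\int_{1-\beta}^1\|B_M(\sigma)\|_2^2\,d\sigma\,.
$$
Letting $\beta\to0$, we see that $m_\eps(1)\to B_M(1)$ strongly in $L^2$. The supports are uniformly bounded, so the convergence also holds in $L^1$. In the original variables, $\|m(s)-B_M(s)\|_1\to0$. Together with \eqref{equil} and \eqref{NhN}, this proves the first assertion. The translation in $x$ made in Section 3 is harmless by \eqref{self}.

\smallskip
\noindent\textbf{IV.} We no longer assume bounded variation, which was not used in Section 3. Let $\beta_0=\sqrt{2M/\gamma}$, so that $\max B_M(s)=\beta_0/\sqrt s$. By the first assertion and \eqref{NhN},
$$
E(s,\beta_0/\sqrt s)\le\|u(t)-N^h_{B_M(s,\cdot)}(t)\|_1\longrightarrow0\,.
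$$
The number $\beta_1=\limsup_{s\to\infty}\sqrt s\,b(s)$ is finite by Theorem \ref{logdecay}. Suppose that $\beta_1>\beta_0$. Choose $\beta$ and $\delta\in(0,1]$ such that
$$
\max\{\beta_0,\beta_1/2\}<\beta\,,\qquad(1+\delta)^{3/2}\beta<\beta_1\,.
$$
Put $A=\beta/\sqrt s$ and $\tau=\delta s/(4L)$. Then $A^2\tau$ does not depend on $s$, so Lemma \ref{dg} applies with $s_0=s$ for all large $s$. It gives $b((1+\delta)s)\le(1+\delta)\beta/\sqrt s$. Thus $\beta_1\le(1+\delta)^{3/2}\beta$, a contradiction.

Therefore $\beta_1\le\beta_0$, and \eqref{NhN} yields
$$
\limsup_{t\to\infty}\ t\sqrt{\log t}\ \|u(t)\|_\infty^{k+1}\le\frac{k+1}k\,\beta_0=\Bigl(\frac{2(k+1)(k+2)}k\,M\Bigr)^{1/2}\,,
$$
which is the second assertion.
\end{proof}

\section{Asymptotic profiles in the general case -- proof of Theorem \ref{main}}

Now $d\ge2$ and $\kappa$ are arbitrary. Denote by $S_t$ the semigroup generated by \eqref{cl}. We proceed in three steps.

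\smallskip
\noindent\textbf{I.} Let us say that a curve $t\mapsto v(t)\in L^1(\R^d)$, defined for large $t$, \emph{has a profile} if $\|v(t)-\cU_P(t)\|_1\to0$ for some $0\le P\in L^1(\R^{d-1-\kappa})$. By \eqref{iso}, such a $P$ is unique.

This property is stable under approximation. Indeed, suppose that the curves $v_n$ have profiles $P_n$ and that
$$
e_n:=\limsup_{t\to\infty}\|v(t)-v_n(t)\|_1\longrightarrow0\,.
$$
By \eqref{iso}, $\|P_n-P_{n'}\|_1\le e_n+e_{n'}$, so $P_n$ converges in $L^1$ to some $P$. Since $\limsup_t\|v(t)-\cU_P(t)\|_1\le e_n+\|P_n-P\|_1$ for every $n$, the curve $v$ has the profile $P$.

\smallskip
\noindent\textbf{II.} We show that every non-negative solution to \eqref{cl}, starting at any initial time, has a profile. By step I and $L^1$-contraction, we may assume that its datum is smooth and compactly supported. Then $\|u(t)\|_\infty\le Ct^{-1/(k+1)}$ by Lemma \ref{barrier}.

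For large $T$ let $w_T$ be the solution from Lemma \ref{reduce} with $l=1+\kappa$. By \eqref{nf}, the discarded components satisfy $f_j'(\la)=O(\la^{k+2})$. Therefore
$$
\sup_{t\ge T}\|u(t)-w_T(t)\|_1\le C\int_T^\infty t^{-\frac{k+2}{k+1}}\,dt\le CT^{-\frac1{k+1}}\,,
$$
with $C$ independent of $T$. By step I, it suffices to prove that $w_T$ has a profile.

Let $P$ be the integral of $u(T)$ with respect to the first $l$ variables. We claim that $w_T(t)-\cU_P(t)\to0$ in $L^1(\R^l)$ for almost every value of the remaining variables. If $\kappa=1$, this is Theorem \ref{plane}. If $\kappa=0$, we use $u(T)\le\la_0$ and apply Lemma \ref{oned} and \eqref{NhN}; fixed translations in $t$ and $x$ change $N_m(t)$ by $o(1)$ in $L^1$, as is seen from \eqref{N}. On each slice the $L^1$-distance is at most $2P$. By dominated convergence, $w_T$ has the profile $P$.

\smallskip
\noindent\textbf{III.} Let $u$ be of arbitrary sign. By comparison, $u^+(t)\le S_{t-T}\,u^+(T)$ for $t\ge T$. Conservation of mass then gives
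\begin{equation}\label{trunc}
\|S_{t-T}\,u^+(T)-u^+(t)\|_1=\|u^+(T)\|_1-\|u^+(t)\|_1\,.
\end{equation}
In particular, $\|u^+(t)\|_1$ is non-increasing, so the right hand side tends to zero as $T\to\infty$, uniformly in $t\ge T$. By steps I and II, $u^+$ has a profile $P$.

The function $-u(t,\iota(\mx))$ is an entropy solution for a flux which again satisfies \eqref{nf}, with the same $k$ and $\kappa$. Hence $u^-\circ\iota$ has a profile $Q$. Finally, $\int\cU_P(t)\,d\mx=\int P$, so conservation of mass gives $\int P-\int Q=\int u_0$. If $u_0\ge0$, then $u^-=0$ and $Q=0$.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{decay}:}
By the symmetry used in step III, it is enough to consider $u^+$. If $\kappa=0$, the upper bound follows from Lemma \ref{barrier} applied to $S_tu_0^+$. If $\kappa=1$, we compare $u$ with the solution issuing from $\|u_0\|_\infty\one_{\{|x|,|y|\le X\}}$, with $X$ large. That solution does not depend on $\mz$, so Theorem \ref{logdecay} applies to it.

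For $0<\theta<\|\Theta_P\|_\infty$, Theorem \ref{main} and \eqref{self} give
$$
\lim_{t\to\infty}\|(u^+(t)-\theta R(t))^+\|_1=\|(\Theta_P-\theta)^+\|_1>0\,.
$$
Hence $\liminf_t\|u^+(t)\|_\infty/R(t)\ge\|\Theta_P\|_\infty$, which is positive if $P\ne0$.

Let $d=2$ and $\kappa=1$. We apply Theorem \ref{plane} to the majorant $S_{t-T}\,u^+(T)$ from \eqref{trunc}, unless it vanishes identically. Its mass tends to $P$ as $T\to\infty$, so $\limsup_t\|u^+(t)\|_\infty/R(t)\le\|\Theta_P\|_\infty$. This gives the stated limit.
\qed

\section{Concluding remarks}

We end with two consequences of the theorems and with what they leave open.

\begin{itemize}
\item[1.] The semigroup $S_t$ extends by continuity to $L^1(\R^d)$, and by step I of Section 5 so does Theorem \ref{main}. This covers the unbounded integrable solutions of the Burgers equation studied in \cite{SS}. For bounded, compactly supported data, interpolation between Theorems \ref{main} and \ref{decay} gives
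$$
\|u(t)-\cU_P(t)+\cU_Q(t)\circ\iota\|_q=o\bigl(R(t)^{1-1/q}\bigr)\,,\qquad1\le q<\infty\,.
$$

\item[2.] The planar Burgers equation has no non-trivial entropy solution of the self-similar form $t^{-1/2}v(x/\sqrt t,y)$ with $v\in L^1\cap L^\infty$. Indeed, for such a solution $\int|u|\,dx$ does not depend on $t$, whereas by Theorem \ref{main} it tends to zero in $L^1_{loc}(\R_y)$.

\item[3.] We obtain no rate of convergence, and in general no formula for $P$ and $Q$ in terms of $u_0$. Fluxes which are affine to infinite order at the origin are not covered; they include linear transport, for which there is no decay. Nor do we cover non-smooth fluxes such as $(|\la|^{q_1},|\la|^{q_2})$ with $1<q_1<q_2<q_1+1$. For those, scaling suggests a self-similar profile which spreads algebraically in both directions. This regime does not occur for smooth fluxes, since their orders of vanishing are integers.
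\end{itemize}

\end{document}
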